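\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\fin}{\hfill$\square$\medskip}
\begin{document}
\begin{center}
{\Large\bf The threshold for unconditional well-posedness\\[1mm] of the Benjamin-Ono equation on the circle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip0.5cm
\noindent{\bf Abstract.} {\small We find all $s\ge0$ for which distributional solutions of the Benjamin-Ono equation that are bounded in $H^s(\T)$ are determined by their initial values. This holds if and only if $s>\frac{11-2\sqrt{30}}4=0.01138\ldots$ The same number is the threshold for the conservation of the $L^2$ norm.}

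\section{Introduction, notations and main result}
\subsection{Introduction}
We study real-valued solutions of the Benjamin-Ono equation
$$
\partial_tu=\partial_x\big(|D|u-u^2\big),\qquad x\in\T=\R/2\pi\Z,\qquad D=-i\partial_x, \leqno{\rm(BO)}
$$
which describes long internal waves in a deep fluid \cite{B}. The substitution $U(t,x)=2u(-t,x)$ gives the form $U_t+\mathcal HU_{xx}-UU_x=0$, where $\mathcal H$ is the Hilbert transform.

Using the gauge transform of Tao \cite{T}, Molinet proved global well-posedness in the energy space $H^{1/2}(\T)$ \cite{M1}, and then in $L^2(\T)$ \cite{M2}. G\'erard, Kappeler and Topalov \cite{GKT} reached the optimal range $s>-1/2$ by means of the Birkhoff coordinates of \cite{GK}. Another proof, which also covers the line, is due to Killip, Laurens and Vi\c san \cite{KLV}. We write $S(t)$ for the resulting flow. If $u_0\in H^s(\T)$ with $s\ge0$, then $S(t)u_0$ solves (BO) in the sense of distributions, is continuous and bounded on $\R$ with values in $H^s$, and has constant $L^2$ norm. If $u_0$ is smooth, so is $S(t)u_0$, and all its derivatives are bounded.

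These theorems give uniqueness in an auxiliary space, or among limits of smooth solutions. However, the equation makes sense for every $u\in L^\infty_tL^2_x$, and one wants to know whether it has other solutions. Following Kato \cite{Ka}, well-posedness in $H^s$ is called {\it unconditional} if $S(t)u_0$ is the only solution in $C([0,T];H^s)$ with datum $u_0$. On the line this was proved for $s=1/2$ by Burq and Planchon \cite{BP}, for $s>1/4$ by Molinet and Pilod \cite{MP}, and for $s>3-2\sqrt2$ by Mo\c sincat and Pilod \cite{MoP}. On the circle it was proved for $s\ge1/2$ in \cite{MP}, and the best result we know of is that of Kishimoto \cite{Ki}, for $s>1/6$. For the KdV equation, unconditional uniqueness holds in the whole range $s\ge0$ (\cite{Z}, \cite{BIT}). The non-uniqueness examples of Christ \cite{C} for periodic dispersive equations have negative regularity and require an extended notion of solution.

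Our purpose is to settle this question for (BO) on the circle, for all $s\ge0$.

\subsection{Notations}
The circle carries the normalized Lebesgue measure, and $\langle f,g\rangle=\int_\T f\bar g$. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. The symbol $O_p(A)$ stands for a function whose norm in $L^\infty(\R;L^p(\T))$ is $\lesssim A$. The space of real $H^s$ functions with mean zero is $H^s_0$. The spectrum of a function always refers to the variable $x$.

Let $P_\pm$ be the projections on the frequencies $\pm\xi>0$. Fix an even $p\in C_c^\infty(-2,2)$ with $0\le p\le1$ and $p=1$ on $[-1,1]$, and let $P_{\le M}=p(D/M)$. The letters $N,K,K'$ denote dyadic integers $\ge1$. We set
$$
P_N=P_+(P_{\le N}-P_{\le N/2}),\qquad u_N=P_Nu .
$$
Thus $u_N$ has spectrum in $[N/2,2N]$, and $u=\sum_N(u_N+\bar u_N)$ for $u\in H^s_0$. A {\it multiplier at scale $N$} is an operator $q(D/N)$ with $q$ in a fixed bounded subset of $C_c^\infty(\R)$. Its kernel is $O(N(1+N|x|)^{-10})$ on $[-\pi,\pi]$. We let $\tilde P_N$ be such a multiplier, with symbol supported in $[N/8,8N]$ and equal to $1$ on $[N/4,4N]$. Bernstein's inequalities will be used freely.

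We put $\cS=\partial_t+i\partial_x^2$. Finally, $\cC$ is the algebra of functions on $\R\times\T$ with finite norm
$$
\|a\|_{\cC}=\|a\|_{L^\infty}+\sup\frac{|a(t,x)-a(t',x')|}{|t-t'|^{1/4}+|x-x'|^{1/2}} .
$$

\subsection{Main result}
A {\it weak solution} is a real function $u\in L^\infty_tL^2_x$ satisfying (BO) in the sense of distributions. It is Lipschitz in time with values in $H^{-2}$, so $u(t)$ is defined for every $t$.

\begin{theorem}\label{main}
Let $s_*=\dfrac{11-2\sqrt{30}}4$ and $T>0$.
\begin{enumerate}
\item[(i)] If $s>s_*$, every weak solution $u\in L^\infty(0,T;H^s(\T))$ satisfies $u(t)=S(t)u(0)$ on $[0,T]$.
\item[(ii)] For every real $u_0\in C^\infty(\T)$ and every $\varepsilon>0$, there is a weak solution $u\in C(\R;H^{s_*}(\T))$ such that $u(t)=S(t)u_0$ for $t\notin(0,T)$ and
$$
0<\sup_t\|u(t)-S(t)u_0\|_{H^{s_*}}<\varepsilon .
$$
\end{enumerate}
In particular, for $s\ge0$, (BO) is unconditionally well-posed in $H^s(\T)$ if and only if $s>s_*$.
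\end{theorem}

\begin{rem}\rm
For $u_0=0$, part (ii) gives a nonzero solution with compact support in time. Hence all weak solutions in $L^\infty_tH^s$ conserve the $L^2$ norm if and only if $s>s_*$. In this sense $s_*$ plays for (BO) the role of Onsager's exponent $1/3$ for the Euler equations (\cite{CET}, \cite{I}).
\end{rem}

\begin{rem}\rm
Here is a heuristic explanation of the value of $s_*$. Consider a wave packet with frequency $\lambda$, width $1/\mu$ and mass $m$. For its square to act on the frequency $\kappa\ll\lambda$, the packet must be switched on and off over distances $1/\kappa$. This requires a force $\partial_xR$, with $R$ of size $(\kappa+\mu^2/\lambda)(m/\mu)^{1/2}$ in $L^1$. The best choice is $\mu^2=\kappa\lambda$, which gives
$$
m'=m^{1/2}\kappa^{3/4}\lambda^{-1/4}.
$$
The force must in turn be supplied by packets of mass $m'$ and of still higher frequency. If each frequency is the $b$-th power of the previous one, and if all packets have $H^s$ norm of order one, we find $s=\frac{b-3}{4b(2b-1)}$. The maximum over $b>3$ is $s_*$.
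\end{rem}

To prove (i) we measure in $L^\infty_tL^1_x$ how far the dyadic pieces of the gauge transform of $u$ are from solving the linear equation. We show that the decay rate $\gamma$ of this defect improves to $6s/(1+4s-4\gamma)$, and this map has no fixed point when $s$ is above $s_*$. The tools are Tao's gauge transform in the periodic form of \cite{M1}, Strichartz estimates on short time intervals (\cite{BGT}, \cite{KT}), and a normal form identity. Combinations of these tools appear in \cite{Ki} and \cite{MoP}. Instead of estimating the difference of two solutions, we then show that the Birkhoff coordinates of $u$ obey the expected differential equations, by a flux argument in the spirit of \cite{CET}.

Part (ii) is proved by convex integration \cite{DS}. Concentrated travelling profiles and temporal correctors come from \cite{BV} and \cite{MS}. The idea of cancelling an error in time average, with a moving profile that spends more time where the error is large, is used in \cite{BCK}. Two features of our problem need care. There is no pressure, so the error has to stay positive throughout the iteration. Moreover, to reach $s_*$ we cannot lose any power of the frequency.

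Section 2 collects linear estimates, and Section 3 contains the estimates on weak solutions. Part (i) is proved in Section 4. The inductive step of the construction is carried out in Section 5, and part (ii) is deduced in Section 6. A lemma on the Lax operator is proved in the appendix.

\section{Linear estimates}
For $a\in\cC$, let $a^{(N)}$ be the convolution in time of $P_{\le N/100}\,a$ with a smooth mollifier supported in $|t|\le N^{-2}$.

\begin{lem}\label{comm}
Let $\|a\|_\cC\lesssim1$, let $Q$ be a multiplier at scale $N$, and let $1\le q\le\infty$. Then, at each time,
\begin{equation}\label{c1}
\|[Q,a]f\|_{L^q}\lesssim N^{-1/2}\|f\|_{L^q},\qquad \|[Q,a]f\|_{L^\infty}\lesssim\|f\|_{L^2}.
\end{equation}
Moreover
\begin{equation}\label{c2}
|a-a^{(N)}|\lesssim N^{-1/2},\qquad|\partial_xa^{(N)}|\lesssim N^{1/2},\qquad|\partial_ta^{(N)}|+|\partial_x^2a^{(N)}|\lesssim N^{3/2}.
\end{equation}
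\end{lem}
{\it Proof.} The commutator is dominated by the convolution with $N|x|^{1/2}(1+N|x|)^{-10}$. This function is $O(N^{-1/2})$ in $L^1$ and $O(1)$ in $L^2$, whence \eqref{c1}. The bounds \eqref{c2} are the usual ones for the regularization of a H\"older function. \fin

\begin{lem}\label{stri}
If $y$ has spectrum in $[K/2,2K]$ and $J$ is an interval with $|J|\le1/K$, then
$$
\frac1{|J|}\int_J\|y(t)\|_{L^\infty}dt\lesssim|J|^{-1/4}\|y\|_{L^\infty_tL^2_x}+|J|^{1/2}\|\cS y\|_{L^\infty_tL^1_x}.
$$
\end{lem}
{\it Proof.} By van der Corput's second derivative test, the kernel of $e^{-it\partial_x^2}\tilde P_K$ is $O(K|t|^{1/2}+|t|^{-1/2})$. This is $O(|t|^{-1/2})$ for $|t|\le1/K$. The $TT^*$ argument then bounds free solutions with spectrum in $[K/2,2K]$ in $L^4(J;L^\infty)$ by their $L^2$ norm, which gives the first term. The Duhamel integral is bounded pointwise by a constant times $\int_J|t-t'|^{-1/2}\|\cS y(t')\|_{L^1}dt'$, which gives the second. \fin

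We shall also use the identity
$$
\cS(Y\bar Y')=(\cS Y)\bar Y'+Y\,\overline{\cS Y'}+2i\partial_x(Y\partial_x\bar Y'),
$$
for trigonometric polynomials $Y,Y'$ that are Lipschitz in time. It yields
\begin{equation}\label{nf}
2i\tilde P_N(Y\partial_x\bar Y')=\cS B_N(Y,Y')-E_N(Y,Y'),
\end{equation}
where $B_N=\partial_x^{-1}\tilde P_N(Y\bar Y')$ and $E_N=\partial_x^{-1}\tilde P_N\big((\cS Y)\bar Y'+Y\,\overline{\cS Y'}\big)$. At each time,
\begin{equation}\label{BE}
\begin{aligned}
\|B_N\|_{L^1}&\lesssim N^{-1}\|Y\|_{L^2}\|Y'\|_{L^2},\\
\|E_N\|_{L^1}&\lesssim N^{-1}\big(\|\cS Y\|_{L^1}\|Y'\|_{L^\infty}+\|Y\|_{L^\infty}\|\cS Y'\|_{L^1}\big).
\end{aligned}
\end{equation}

\section{Gauge transform and nonlinear estimates}
In this section $s_*<s\le1/8$, and $u\in L^\infty(\R;H^s_0)$ is a weak solution. Constants may depend on $s$ and on $\|u\|_{L^\infty_tH^s}$.

\subsection{The gauge transform of a weak solution}
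The equation gives $\partial_tu\in L^\infty_tH^{s-2}$. By interpolation, $u\in C(\R;L^2)$ and
\begin{equation}\label{hold}
\|u(t)-u(t')\|_{H^{s-1/2}}\lesssim|t-t'|^{1/4}.
\end{equation}
Set
$$
F=\partial_x^{-1}u-\int_0^t\|u(t')\|_{L^2}^2\,dt',\qquad g=e^{-iF},\qquad z=ug=i\partial_xg .
$$
Then $F_t=|D|u-u^2\in L^\infty_tH^{-1}$, $g\in L^\infty_tH^1$ and $z\in L^\infty_tH^s$. Since $H^{s+1/2}\subset L^\infty$, \eqref{hold} shows that $g\in\cC$.

Multiplication is continuous from $H^1\times H^{-1}$ to $H^{-1}$. Regularizing $F$ in $x$ therefore justifies the formulas $g_t=-ig(|D|u-u^2)$ and $g_{xx}=-igu_x-gu^2$. They give $\cS g=2g\,\partial_xP_-u$. We apply $i\partial_xP_N$ and use $P_Kg=-i\partial_x^{-1}z_K$. In view of the signs of the frequencies,
\begin{equation}\label{eqz}
\cS z_N=2\partial_xP_N\sum_{K\ge N/4}\ \sum_{K'\le4K}\partial_x^{-1}z_K\;\partial_x\bar u_{K'} .
\end{equation}
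The general term of this series is $O_1(K^{-1-s}K'^{\,1-s})$, so that
\begin{equation}\label{start}
\cS z_N=O_1(N^{1-2s}).
\end{equation}

We say that $(H_\gamma)$ holds if, for each $N$, there is a function $y_N$ with spectrum in $[N/2,2N]$ such that, uniformly in $N$,
$$
z_N=y_N+O_2(N^{-1/2}),\qquad\cS y_N=O_1(N^{1-\gamma}). \leqno{(H_\gamma)}
$$
In that case $y_N=O_2(N^{-s})$. By \eqref{start}, $(H_{2s})$ holds with $y_N=z_N$. The rest of the section is devoted to the following two statements.

\begin{pro}\label{boot}
Property $(H_{1/4})$ holds.
\end{pro}

\begin{pro}\label{tri}
Let $\|a\|_\cC\lesssim1$, with $a$ supported in a fixed bounded time interval. For $j=1,2,3$, let $v_j$ be $Q_ju_{N_j}$ or its complex conjugate, where $Q_j\in\{{\rm Id},P_{\le M},P_{\le M}^2\}$. Then, uniformly in $M\ge1$,
$$
\Big|\int_\R\int_\T a\,v_1v_2v_3\Big|\lesssim\max(N_1,N_2,N_3)^{-2s/3}.
$$
\end{pro}

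\subsection{Proof of Proposition \ref{boot}}
\begin{lem}\label{height}
Assume $(H_\gamma)$ with $2s\le\gamma\le1/4$, and let $\eta=(1-2s-\gamma)/3>0$. For every $K$ and every bounded interval $J$,
$$
\frac1{|J|}\int_J\|y_K(t)\|_{L^\infty}dt\lesssim K^\eta+|J|^{-1/4}K^{-s}.
$$
\end{lem}
{\it Proof.} The number $\tau=K^{-4(1+s-\gamma)/3}$ satisfies $\tau\le1/K$ and $\tau^{-1/4}K^{-s}=\tau^{1/2}K^{1-\gamma}=K^\eta$. If $|J|\le\tau$ we apply Lemma \ref{stri}. Otherwise we first split $J$ into intervals with lengths in $[\tau/2,\tau]$. \fin

\begin{lem}\label{improve}
Assume $(H_\gamma)$ with $2s\le\gamma\le1/4$. Then $(H_{\gamma'})$ holds whenever
$$
0<\gamma'\le\frac14\qquad\mbox{and}\qquad\gamma'<\Gamma(\gamma):=\frac{6s}{1+4s-4\gamma}.
$$
\end{lem}
{\it Proof.} Let $\beta=3/(1+4s-4\gamma)$. Then $\Gamma(\gamma)=2s\beta$ and $\eta-\gamma=1/\beta-2s$.

We first express \eqref{eqz} in terms of the $y_K$. Since $u=\bar gz$, \eqref{c1} and $(H_\gamma)$ give
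$$
\partial_x\bar u_{K'}=g\,\partial_x\bar y_{K'}+O_2(K'^{\,1/2}),\qquad\partial_x^{-1}z_K=\partial_x^{-1}y_K+O_2(K^{-3/2}).
$$
The remainders contribute $O_1(N^{-1/2})$ to the double sum in \eqref{eqz}. By \eqref{c2}, so does the replacement of $g$ by $g^{(N)}$. The terms with $K>N^\beta$ contribute $O_1(N^{-2s\beta})$. As $g^{(N)}$ has spectrum in $|\xi|\le N/50$, we obtain
$$
\cS z_N=2\partial_xP_N\Big[g^{(N)}{\sum}'\,\tilde P_N\big(\partial_x^{-1}y_K\,\partial_x\bar y_{K'}\big)+O_1(N^{-\gamma'})\Big],
$$
where $\sum'$ runs over $N/4\le K\le N^\beta$ and $K'\le4K$.

We now apply \eqref{nf} with $Y=\partial_x^{-1}y_K$ and $Y'=y_{K'}$. Let $B=\sum'B_N(Y,Y')$ and $E=\sum'E_N(Y,Y')$. By \eqref{BE}, $B=O_1(N^{-2})$ and
$$
\|E(t)\|_{L^1}\lesssim N^{-1}{\sum}'\Big(K^{-\gamma}\|y_{K'}(t)\|_{L^\infty}+K^{-1}K'^{\,1-\gamma}\|y_K(t)\|_{L^\infty}\Big).
$$
Let $J$ be any interval of length $N^{-2}$. Lemma \ref{height} gives
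\begin{align*}
\frac1{|J|}\int_J\|E(t)\|_{L^1}dt&\lesssim N^{-1}\sum_{N/4\le K\le N^\beta}\big(K^{1/\beta-2s}+N^{1/2}K^{-\gamma}\big)\\
&\lesssim N^{-2s\beta}\log(2N)+N^{-1/2}\lesssim N^{-\gamma'}.
\end{align*}
On the other hand, by \eqref{c2},
$$
g^{(N)}\cS B-\cS(g^{(N)}B)=-(\cS g^{(N)})B-2i\,\partial_xg^{(N)}\partial_xB=O_1(N^{-1/2}).
$$
Set $c=-i\partial_xP_N(g^{(N)}B)$ and $e=\cS(z_N-c)$. We have shown that
$$
c=O_1(N^{-1}),\qquad\sup_{|J|=N^{-2}}\frac1{|J|}\int_J\|e(t)\|_{L^1}dt\lesssim N^{1-\gamma'}.
$$

It remains to turn this averaged bound into a uniform one. Let
$$
d(t)=\int_0^{N^{-2}}(1-N^2t')\,e(t-t')\,dt'=O_1(N^{-1-\gamma'}).
$$
Then
$$
\cS(z_N-c-d)=N^2\int_0^{N^{-2}}e(t-t')\,dt'-i\partial_x^2d=O_1(N^{1-\gamma'}).
$$
Both $c$ and $d$ have spectrum in $[N/2,2N]$, so they are $O_2(N^{-1/2})$. Hence the functions $z_N-c-d$ satisfy $(H_{\gamma'})$. \fin

Now
$$
\Gamma(\gamma)-\gamma=\frac{4\gamma^2-(1+4s)\gamma+6s}{1+4s-4\gamma}.
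$$
The discriminant of the numerator is $16s^2-88s+1$, whose roots are $(11\pm2\sqrt{30})/4$. It is negative since $s_*<s\le1/8$. Thus $\Gamma(\gamma)-\gamma$ has a positive minimum on $[2s,1/4]$. Finitely many applications of Lemma \ref{improve} therefore lead from $(H_{2s})$ to $(H_{1/4})$. \fin

\subsection{Proof of Proposition \ref{tri}}
Let $N_*=\max N_j$. We have $v_1v_2v_3=O_1(N_*^{1/2-s})$. If the spectrum of this product lies in $|\xi|\ge N_*/4$, we may replace $a$ by $a-P_{\le N_*/10}\,a=O_\infty(N_*^{-1/2})$, and the result follows. This covers the case where the frequencies of the three factors have the same sign. After conjugation and relabelling, we may therefore assume that
$$
v_1=Q_1u_K,\qquad v_2=\overline{Q_2u_{K'}},\qquad v_3=\overline{Q_3u_N},\qquad N\le K'.
$$
The same argument applies if $K\ge32K'$ or $K'\ge32K$. So we also assume that $K\sim K'\sim N_*$.

Take the functions given by $(H_{1/4})$ and set $Y_1=Q_1y_K$, $Y_2=Q_2y_{K'}$, $Y_3=Q_3y_N$. The operator $Q_jP_{N_j}$ is a multiplier at scale $N_j$, uniformly in $M$. Hence \eqref{c1} gives
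$$
v_1=\bar gY_1+O_2(K^{-1/2}),\qquad v_2=g\bar Y_2+O_2(K^{-1/2}),\qquad v_3=g\bar Y_3+O_\infty(1).
$$
Here $Y_1,Y_2=O_2(K^{-s})$ and $Y_3=O_\infty(N^{1/2})$. Using also \eqref{c2}, we get
$$
\iint a\,v_1v_2v_3=\iint Y_1\bar Y_2\,\bar Z+O(K^{-s}),\qquad Z=\overline{(ag)^{(N)}}\;Y_3 .
$$
The function $Z$ has spectrum in $[N/4,4N]$, and its time support lies in a fixed interval $J$ with $|J|\ge1$. By \eqref{c2} and $(H_{1/4})$, we have $Z=O_\infty(N^{1/2})$ and $\cS Z=O_\infty(N^2)$.

We insert $\tilde P_N$ in front of $Y_1\bar Y_2$ and use \eqref{nf} with $Y=Y_1$ and $Y'=\partial_x^{-1}Y_2$. Since $\cS$ is skew-adjoint, \eqref{BE} yields
$$
\Big|\iint Y_1\bar Y_2\bar Z\Big|\lesssim NK^{-1-2s}+N^{-1/2}K^{-1/4}\int_J\big(\|y_K\|_{L^\infty}+\|y_{K'}\|_{L^\infty}\big)dt .
$$
By Lemma \ref{height} with $\gamma=1/4$, the last integral is $O(K^{1/4-2s/3})$. \fin

\section{Uniqueness above the threshold}
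\subsection{Birkhoff coordinates}
We recall the results of G\'erard and Kappeler \cite{GK} that we need. Let $\Pi$ be the projection on the frequencies $\xi\ge0$, and let $H^\sigma_+$ be the space of complex $H^\sigma$ functions with $\Pi f=f$. For $v\in H^0_0$, the operator
$$
L_vf=Df-\Pi(vf)
$$
is self-adjoint on $H^0_+$, with domain $H^1_+$. Its spectrum consists of simple eigenvalues $\lambda_0<\lambda_1<\cdots$, and $\gamma_n=\lambda_n-\lambda_{n-1}-1\ge0$. There is a unique orthonormal basis of eigenfunctions such that
\begin{equation}\label{norm}
\langle f_0,1\rangle>0,\qquad\langle f_n,e^{ix}f_{n-1}\rangle>0\quad(n\ge1).
\end{equation}
For $n\ge1$ put
$$
c_n(v)=\langle1,f_n\rangle,\qquad\omega_n(v)=n^2-2\sum_{k\ge1}\min(n,k)\gamma_k .
$$
The $n$-th Birkhoff coordinate is $c_n$ times a positive function of the eigenvalues. The Birkhoff map is a homeomorphism on $H^0_0$ which linearizes the flow. In particular:
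\begin{itemize}
\item $\lambda_n$, $c_n$ and $\omega_n$ are continuous on $H^0_0$;
\item the sequences $(\lambda_n(v))_{n\ge0}$ and $(c_n(v))_{n\ge1}$ determine $v$;
\item $\lambda_n(S(t)v)=\lambda_n(v)$ and $c_n(S(t)v)=e^{it\omega_n(v)}c_n(v)$.
\end{itemize}
The next lemma is proved in the appendix.

\begin{lem}\label{grad}
Let $0<s<1/2$, let $\cK$ be a closed ball of $H^s_0$, and let $\Phi$ be one of the functions $\lambda_n$, $c_n$. At each $v\in\cK$ the function $\Phi$ is differentiable, and $d\Phi(v)\phi=\int_\T a(v)\phi$ for a function $a(v)$ such that, uniformly for $v,v'\in\cK$,
\begin{gather}
\|a(v)\|_{H^1}\lesssim1,\qquad\|a(v)-a(v')\|_{L^\infty}\lesssim\|v-v'\|_{H^{s-1/2}},\label{g1}\\
\big\|\partial_xa(v)-i(P_+v-P_-v)\,a(v)\big\|_{L^\infty}\lesssim1.\label{g2}
\end{gather}
\end{lem}

\subsection{Proof of Theorem \ref{main} (i)}
We may assume that $s\le1/8$. The mean $c$ of $u$ is constant, and replacing $u$ by $u(t,x+2ct)-c$ we may assume that it vanishes. We extend $u$ by $S(t)u(0)$ for $t<0$ and by $S(t-T)u(T)$ for $t>T$. This gives a weak solution in $L^\infty(\R;H^s_0)$, to which Section 3 applies.

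The function $v=P_{\le M}u$ stays in a ball of $H^s_0$ independent of $M$, and solves
$$
\partial_tv=\partial_x(|D|v-v^2)-\partial_xR_M,\qquad R_M=P_{\le M}(u^2)-v^2 .
$$
Let $(\Phi,\Omega)$ be $(\lambda_n,0)$ or $(c_n,\omega_n)$. The evolution law along smooth solutions shows that $d\Phi(v)\,\partial_x(|D|v-v^2)=i\Omega(v)\Phi(v)$. Therefore
\begin{equation}\label{flux}
\frac d{dt}\Phi(v)-i\Omega(v)\Phi(v)=\int_\T\partial_xa(v)\,R_M .
\end{equation}

We claim that the right-hand side tends to $0$ in $\mathcal D'(\R)$ as $M\to\infty$. Let $\chi\in C_c^\infty(\R)$ and $a_M=\chi(t)a(v(t))$. By \eqref{hold} and \eqref{g1}, $a_M$ is bounded in $\cC$. Since $R_M\to0$ in $L^1_{\rm loc}(\R\times\T)$, \eqref{g2} reduces the claim to
$$
\iint a_M\,(P_\pm v)\,R_M\longrightarrow0 .
$$
By \eqref{c1}, $\|[P_{\le M},a_M]P_\pm v\|_{L^\infty}\lesssim M^{-1/2}\|P_\pm v\|_{L^\infty}\lesssim M^{-s}$. Up to $O(M^{-s})$, the integral is thus equal to
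$$
\iint a_M\Big[(P_{\le M}^2P_\pm u)\,u^2-(P_{\le M}P_\pm u)(P_{\le M}u)^2\Big].
$$
We expand each copy of $u$ as $\sum_N(u_N+\bar u_N)$. The terms in which the three dyadic frequencies are at most $M/2$ cancel. By Proposition \ref{tri}, the sum of the others is bounded by a constant times
$$
\sum_{N>M/2}N^{-2s/3}\log^2(2N),
$$
which tends to $0$. This proves the claim.

We can now pass to the limit in \eqref{flux} by dominated convergence. Taking $\Phi=\lambda_n$, we find that all the eigenvalues of $L_{u(t)}$ are constant. Hence so are the $\omega_n(u(t))$. Taking $\Phi=c_n$, we then get $c_n(u(t))=e^{it\omega_n}c_n(u(0))$. Thus $u(t)$ and $S(t)u(0)$ have the same $\lambda_n$ and $c_n$, and they coincide. \fin

\section{Subsolutions}
This section is independent of the previous ones, and all its constants are absolute. We set
$$
\Lambda=\partial_x|D|-\partial_t,\qquad[f]_\kappa=|f|+\kappa^{-1}|\partial_xf|+\kappa^{-2}|\partial_tf| .
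$$
Note that $[f]_\kappa$ is a function of $(t,x)$, and that $[f_1f_2]_\kappa\le[f_1]_\kappa[f_2]_\kappa$.

Let $I$ be a compact interval. A {\it $(\kappa,m,I)$-subsolution} is a pair $(u,R)$ of smooth real functions on $\R\times\T$ such that $\partial_xR=0$ for $t\notin I$ and, at all times,
\begin{gather}
\Lambda u=\partial_x(u^2+R),\label{s1}\\
R\ge m,\qquad\int_\T R\le2m,\label{s2}\\
|\partial_xR|\le\kappa R,\qquad|\partial_tR|\le\kappa^2R,\qquad[u]_\kappa\le\kappa^{1/2}.\label{s3}
\end{gather}

\begin{pro}\label{step}
There is a constant $C_*$ with the following property. Let $(u,R)$ be a $(\kappa,m,I)$-subsolution, and assume that
$$
\kappa\ge C_*,\quad\kappa^{-1/2}\le m\le1,\quad\kappa^{11/2}\le\kappa'\le\kappa^6,\quad m'\ge C_*m^{1/2}\kappa^{3/4}\kappa'^{\,-1/4}.
$$
Let $I'$ be the closed $7\kappa^{-2}$-neighborhood of $I$. Then there is a $(\kappa',m',I')$-subsolution $(u+W,R')$ such that $W=0$ for $t\notin I'$ and
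\begin{equation}\label{sizeW}
\|W\|_{L^\infty_tL^2_x}\sim m^{1/2},\qquad\|W\|_{L^\infty_tH^1_x}\lesssim\kappa'm^{1/2}.
\end{equation}
\end{pro}

The proof occupies the rest of the section, and $\kappa$ is always assumed large. Let $\lambda\in[\kappa^5,\kappa^6]$ be an integer, to be fixed at the end, and put
$$
\mu=(\kappa\lambda)^{1/2},\qquad r=\kappa(m/\mu)^{1/2}=m^{1/2}\kappa^{3/4}\lambda^{-1/4}.
$$
The assumptions imply
\begin{equation}\label{par}
\kappa^3\le\mu\le\lambda^{3/5},\qquad\kappa^{-3/4}\le r/m\le\kappa^{-1/4},\qquad m\kappa\mu/\lambda\le\kappa^{-1/2}r .
\end{equation}
We call a smooth function $e$ {\it negligible} if it vanishes for $t\notin I'$ and $[e]_\lambda\lesssim\lambda^{-1}$. Note that $\lambda^{-1}\le r$.

\subsection{Decomposition of the error}
By \eqref{s3}, $R$ varies by a bounded factor on boxes with sides $O(\kappa^{-2})$ in $t$ and $O(\kappa^{-1})$ in $x$. In particular $R\lesssim\kappa m$. Mollify $R$ with a nonnegative compactly supported kernel, at scale $\kappa^{-4}$ in $t$ and $\kappa^{-2}$ in $x$, and multiply the result by $1-C/\kappa$. For a suitable constant $C$ this gives a function $R_1$ with
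\begin{equation}\label{R1}
0\le R-R_1\lesssim R/\kappa,\qquad|\partial_x^i\partial_t^kR_1|\lesssim_{i,k}\kappa^{(2i-1)_++4k}R .
\end{equation}

Let $J=\lceil\kappa\rceil$, $t_l=l\kappa^{-2}$ for $l\in\Z$, and $x_j=2\pi j/J$ for $j\in\Z/J\Z$. Choose a real $\varphi\in C_c^\infty(-1,1)$ with $\sum_l\varphi(\cdot-l)^2=1$, and define on $\R\times\T$
$$
\varphi_{l,j}=\varphi\big(\kappa^2(t-t_l)\big)\,\varphi\Big(\frac{J(x-x_j)}{2\pi}\Big),\qquad\psi_{l,j}=\sum_{|l'-l|\le1,\ |j'-j|\le1}\varphi_{l',j'}^2 .
$$
Then $\psi_{l,j}=1$ on the support of $\varphi_{l,j}$. From now on we only use the indices $l$ with ${\rm dist}(t_l,I)\le5\kappa^{-2}$.

To the cell $(l,j)$ we attach $n_{l,j}=\lceil R(t_l,x_j)/m\rceil$ labels $\alpha$. Each label will carry one wave packet. We have $n_{l,j}\sim R/m$ on the support of $\psi_{l,j}$. Hence, by \eqref{s2},
\begin{equation}\label{count}
\sum_jn_{l,j}\lesssim\kappa\qquad\mbox{for each }l .
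\end{equation}
Let $C_1$ be a constant to be chosen. For $\alpha$ attached to $(l,j)$, define successively
$$
b_\alpha=C_1r\,\psi_{l,j},\qquad R_2=R_1-\sum_{\alpha'}b_{\alpha'},\qquad a_\alpha=\varphi_{l,j}\,(R_2/n_{l,j})^{1/2}.
$$
We have $\sum b_\alpha\lesssim C_1(r/m)R$ and $r/m\le\kappa^{-1/4}$. So, if $\kappa$ is large in terms of $C_1$, then $R_2\sim R$ and $R_2$ obeys the derivative bounds in \eqref{R1}. It follows that
\begin{equation}\label{ab}
m^{-1/2}|\partial_x^i\partial_t^ka_\alpha|+m^{-1}|\partial_x^i\partial_t^kb_\alpha|\lesssim_{i,k}\kappa^{(2i-1)_++4k}.
\end{equation}
These constants, and all those that appear before $C_1$ is fixed, do not depend on $C_1$.

Let $\theta(t)=\sum_{l,j}\varphi_{l,j}^2$. By construction,
\begin{equation}\label{dec}
\sum_\alpha(a_\alpha^2+b_\alpha)=R_1-(1-\theta)R_2 .
\end{equation}
The function $(1-\theta)R_2$ depends only on $t$. Indeed, $\theta(t)\ne1$ implies ${\rm dist}(t,I)>4\kappa^{-2}$. At such times $R_1$ is independent of $x$, and the numbers $n_{l,j}$ involved in $\sum b_\alpha$ are independent of $j$. Finally, $\sum_j\psi_{l,j}$ is independent of $x$.

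\subsection{The wave packets}
Fix real functions $\chi\in C_c^\infty(-1,1)$ and $\tilde\chi\in C_c^\infty(-2,2)$ with $\tilde\chi>0$ on $[-1,1]$ and $\int_\R\chi^2=\int_\R\tilde\chi^2=2\pi$. Let $h$ and $\tilde h$ be the $2\pi$-periodizations of $\mu^{1/2}\chi(\mu\,\cdot)$ and $\mu^{1/2}\tilde\chi(\mu\,\cdot)$. Their squares have mean $1$.

For each $l$, number all the labels attached to the cells $(l,j)$, $j\in\Z/J\Z$, by $\nu=1,2,\dots$ By \eqref{count}, $\nu\lesssim\kappa$. Let $\bar l\in\{0,1,2,3\}$ be the residue of $l$ modulo $4$, and set
$$
y_\alpha=x_j+\frac{2\pi\nu}J+(4\nu+\bar l)\kappa^{-5/2},
$$
$$
h_\alpha=h(x+2\lambda t-y_\alpha),\qquad\tilde h_\alpha=\tilde h(x+2\lambda t-y_\alpha).
$$
This choice has two consequences.
\begin{itemize}
\item The functions $a_\alpha h_\alpha$ have disjoint supports. Indeed, two labels whose cells overlap in time have different values of $4\nu+\bar l$. The corresponding points $y_\alpha\in\T$ are then at distance at least $\kappa^{-5/2}>4/\mu$.
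\item At any given time, only $O(1)$ of the functions $a_\alpha h_\alpha$ and $b_\alpha\tilde h_\alpha^2$ are not identically zero. Indeed, this requires $|t-t_l|\le2\kappa^{-2}$ and $2\lambda t-2\pi\nu/J=O(1/J)$ modulo $2\pi$.
\end{itemize}
With $\phi=\lambda x+\lambda^2t$, we define
$$
A=\sum_\alpha a_\alpha h_\alpha,\qquad\rho=\sum_\alpha b_\alpha\tilde h_\alpha^2,
$$
$$
w=\sqrt2A\cos\phi,\qquad\Psi_0=\sqrt2\lambda^{-1}A\sin\phi,\qquad W_0=\partial_x\Psi_0 .
$$
The function $\rho$ will be kept in the new error in order to make it positive.

Let $\Sigma$ be the union of the supports of the $a_\alpha h_\alpha$. Its time slices have measure $O(1/\mu)$. By \eqref{par} and \eqref{ab}, $|\partial_x^i\partial_t^kA|\lesssim_{i,k}(m\mu)^{1/2}\mu^i(\lambda\mu)^k$. Hence
\begin{equation}\label{W0}
[w]_\lambda+[W_0]_\lambda\lesssim(m\mu)^{1/2}{\bf1}_\Sigma,\qquad[W_0-w]_\lambda\lesssim\frac\mu\lambda(m\mu)^{1/2}{\bf1}_\Sigma .
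\end{equation}
On positive frequencies $\partial_x|D|=-i\partial_x^2$. Since $\mu\le\lambda^{3/5}$, the negative frequency part of $Ae^{i\phi}$ and its derivatives are smaller than any power of $1/\lambda$. Thus $\Lambda\Psi_0$ differs by a negligible function from
$$
e_0=\sqrt2\lambda^{-1}\im\big[e^{i\phi}(2\lambda A_x-A_t-iA_{xx})\big].
$$
The operator $2\lambda\partial_x-\partial_t$ annihilates $h_\alpha$. Using $|\partial_xa_\alpha|\lesssim\kappa m^{1/2}$, the other bounds in \eqref{ab}, and $\mu^2=\kappa\lambda$, we find
\begin{equation}\label{e0}
[e_0]_\lambda\lesssim\kappa(m\mu)^{1/2}{\bf1}_\Sigma=r\mu\,{\bf1}_\Sigma .
\end{equation}

\subsection{The corrector}
\begin{lem}\label{corr}
There is a smooth real function $\Psi_1$, vanishing for $t\notin I'$, such that
$$
\Lambda\Psi_1-\Big(w^2+\rho-\sum_\alpha(a_\alpha^2+b_\alpha)\Big)
$$
is negligible and $W_1=\partial_x\Psi_1$ satisfies $[W_1]_\lambda\lesssim\kappa^{-1/2}r$.
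\end{lem}
{\it Proof.} Since the packets have disjoint supports, the expression in parentheses equals
$$
\sum_\alpha\Big(a_\alpha^2(h_\alpha^2-1)+b_\alpha(\tilde h_\alpha^2-1)+a_\alpha^2h_\alpha^2\cos2\phi\Big).
$$
By \eqref{count}, $O(\kappa)$ labels contribute at each time. Expanding $h^2$ and $\tilde h^2$ in Fourier series, we get terms $\sigma_nf(t,x)e^{i(\xi x+\tau t)}$. Here $f$ is $a_\alpha^2$ or $b_\alpha$, $|\sigma_n|\lesssim_k(1+|n|/\mu)^{-k}$ for every $k$, and
$$
(\xi,\tau)=(n,2\lambda n)\ \mbox{ with }n\ne0,\qquad\mbox{or}\qquad(\xi,\tau)=\pm(2\lambda+n,\,2\lambda^2+2\lambda n).
$$
The function $f(t,\cdot)$ is supported in an interval of length $O(1/\kappa)$. From \eqref{ab} and the inequality $\sum|\hat f|\lesssim\|f\|_{L^2}^{1/2}\|f\|_{H^1}^{1/2}$, applied to the derivatives of $f$, we deduce
\begin{equation}\label{wiener}
\sum_{\zeta\in\Z}|\zeta|^i\,|\partial_t^k\hat f(t,\zeta)|\lesssim_{i,k}m\,\kappa^{2i+4k}.
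\end{equation}
As $\mu\le\lambda^{3/5}$ and $\kappa^2\le\lambda^{2/5}$, the total contribution of $|n|>\lambda^{3/4}$ and of $|\zeta|>\lambda^{9/20}$ is negligible. For the remaining terms, the number
$$
\delta=i\big((\xi+\zeta)|\xi+\zeta|-\tau\big)
$$
satisfies $|\delta|\gtrsim\lambda|\xi|$. In the first case this follows from $(n+\zeta)^2\le\lambda|n|$. In the second case $|\delta|=2\lambda^2+O(\lambda^{7/4})$. We have
$$
\Lambda\Big(\sum_{k<k_0}\delta^{-k-1}\partial_t^k\hat f(t,\zeta)\,e^{i((\xi+\zeta)x+\tau t)}\Big)=\big(\hat f-\delta^{-k_0}\partial_t^{k_0}\hat f\big)(t,\zeta)\,e^{i((\xi+\zeta)x+\tau t)}.
$$
Multiply the function on which $\Lambda$ acts by $\sigma_n$, sum over all the remaining terms, and let $\Psi_1$ be the real part of the result. Since $\kappa^4/\lambda\le\lambda^{-1/5}$, the remainder is negligible for a large fixed $k_0$. A further derivative in $x$ or $t$ costs $O(\lambda)$ or $O(\lambda^2)$ respectively. So \eqref{wiener} gives
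$$
[W_1]_\lambda\lesssim\kappa\sum_{(\xi,\tau)}\Big(1+\frac{|n|}\mu\Big)^{-2}\,\frac{m(|\xi|+\kappa^2)}{\lambda|\xi|}\lesssim\frac{m\kappa(\mu+\kappa^2\log\lambda)}\lambda ,
$$
and we conclude by \eqref{par}. \fin

\subsection{Proof of Proposition \ref{step}}
We set $W=W_0+W_1$ and
$$
R'=R-2uW-W^2+\Lambda(\Psi_0+\Psi_1)-(1-\theta)R_2+\tfrac32m' .
$$
Since $(1-\theta)R_2$ depends only on $t$, the pair $(u+W,R')$ satisfies \eqref{s1}. For $t\notin I'$ we have $W=0$ and $\partial_xR'=0$. By \eqref{dec} and Lemma \ref{corr},
\begin{equation}\label{Rnew}
R'=\tfrac32m'+(R-R_1)+\rho+e_1+e_2,
\end{equation}
where
$$
e_1=e_0-2(u+W_1)W_0-(W_0^2-w^2)
$$
and $e_2+2uW_1+W_1^2$ is negligible. From \eqref{s3}, \eqref{W0}, \eqref{e0} and Lemma \ref{corr} we obtain
$$
[e_1]_\lambda\lesssim\big(r\mu+\kappa^{1/2}(m\mu)^{1/2}+m\kappa\big){\bf1}_\Sigma\lesssim r\mu\,{\bf1}_\Sigma,\qquad[e_2]_\lambda\lesssim r .
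$$
On $\Sigma$ we have $\rho\gtrsim C_1r\mu$. We now fix $C_1$ so large that $[e_1]_\lambda\le\rho/2$ everywhere.

Only $O(1)$ terms of $\rho$ are present at each time, so $\int_\T\rho\lesssim r$. Also $R-R_1\ge0$ and $\int_\T(R-R_1)\lesssim m/\kappa\le r$. Hence, if $m'/r$ exceeds a suitable constant, \eqref{Rnew} gives
$$
R'\ge m'+\rho/2,\qquad\int_\T R'\le2m' .
$$

We turn to the derivatives of $R'$. Since $|(\tilde h^2)'|\lesssim\mu^{3/2}|\tilde h|\lesssim\mu^{3/2}(\tilde h^2+1)$,
$$
\lambda^{-1}|\partial_x\rho|+\lambda^{-2}|\partial_t\rho|\lesssim\lambda^{-1}\mu^{3/2}(\rho+r)+\lambda^{-1}\kappa\mu r\lesssim\rho+r .
$$
The same expression for $R-R_1$ is $O(\kappa^2m/\lambda)=O(r)$, by \eqref{s3}, \eqref{R1} and $R\lesssim\kappa m$. Consequently, for some constant $C_2\ge1$,
$$
\lambda^{-1}|\partial_xR'|+\lambda^{-2}|\partial_tR'|\le C_2R' .
$$
We choose $\lambda=\lfloor\kappa'/C_2\rfloor$. If $C_*$ is large, then $\lambda\in[\kappa^5,\kappa^6]$ and $m'/r$ is as large as required above. Moreover $[u+W]_{\kappa'}\le\kappa^{1/2}+C\mu^{1/2}\le\kappa'^{\,1/2}$. Thus $(u+W,R')$ is a $(\kappa',m',I')$-subsolution.

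The upper bounds in \eqref{sizeW} follow from \eqref{W0} and Lemma \ref{corr}. For the lower bound, note that $\iint\Lambda\Psi_1=0$. Lemma \ref{corr} therefore gives
$$
\iint w^2\ge\iint\theta R_2-Cr|I'|\gtrsim m|I'| .
$$
Since $w=0$ for $t\notin I'$ and $\|W-w\|_{L^\infty_tL^2_x}\lesssim\kappa^{-1/2}m^{1/2}$, the proof is complete. \fin

\section{Proof of Theorem \ref{main} (ii)}
Let $b=3+\frac12\sqrt{30}$ and $\gamma=2s_*b$. Then $11/2<b<6$ and $0<\gamma<1/2$. A direct computation gives $4s_*b(2b-1)=b-3$, that is,
$$
\gamma b=\frac\gamma2+\frac{b-3}4 .
$$
For integers $q\ge q_0$, with $q_0$ large, we set
$$
\kappa_q=\exp(b^q-q),\qquad m_q=\exp(-\gamma b^q).
$$
These numbers satisfy
\begin{equation}\label{seq}
m_q^{1/2}\kappa_q^{3/4}\kappa_{q+1}^{-1/4}=e^{1/4-q/2}\,m_{q+1},\qquad\kappa_{q+1}^{s_*}m_q^{1/2}=e^{-s_*(q+1)}.
\end{equation}
Hence $(\kappa,m,\kappa',m')=(\kappa_q,m_q,\kappa_{q+1},m_{q+1})$ meets the conditions of Proposition \ref{step} for all $q\ge q_0$.

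Let $u^*(t)=S(t)u_0$. For $q_0$ large, the pair formed by $u^*$ and the constant $m_{q_0}$ is a $(\kappa_{q_0},m_{q_0},[T/3,2T/3])$-subsolution. Iterating Proposition \ref{step}, we obtain $(\kappa_q,m_q,I_q)$-subsolutions $(u^q,R^q)$. All the $I_q$ lie in $(0,T)$ if $7\sum_{q\ge q_0}\kappa_q^{-2}<T/3$. By \eqref{sizeW}, interpolation and \eqref{seq},
$$
\|u^{q+1}-u^q\|_{L^\infty_tH^{s_*}}\lesssim e^{-s_*(q+1)} .
$$
Therefore $u^q$ converges uniformly in time to some $u\in C(\R;H^{s_*})$. This limit equals $u^*$ outside $(0,T)$, and $\sup_t\|u-u^*\|_{H^{s_*}}<\varepsilon$ if $q_0$ is large. In $L^\infty_tL^1_x$ we have $(u^q)^2\to u^2$ and $R^q\to0$. So \eqref{s1} shows that $u$ is a weak solution. Finally, by \eqref{sizeW},
$$
\|u-u^*\|_{L^\infty_tL^2_x}\ge c\,m_{q_0}^{1/2}-C\sum_{q>q_0}m_q^{1/2}>0
$$
for $q_0$ large. This completes the proof of Theorem \ref{main}. \fin

\section{Appendix: proof of Lemma \ref{grad}}
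\subsection{Dependence on the potential}
Let $\sigma=s-1/2\in(-1/2,0)$. Then $H^{\sigma+1}\subset L^\infty$, and multiplication is continuous from $H^\sigma\times H^{\sigma+1}$ to $H^\sigma$. Thus $L_v:H_+^{\sigma+1}\to H_+^\sigma$ is a continuous affine function of $v\in H^\sigma$. If $v\in H^0_0$, then $L_v-\lambda$ is a compact perturbation of $D+1$ between these spaces, and its kernel lies in $H^1_+$. It is therefore invertible unless $\lambda$ is one of the $\lambda_k(v)$.

By the min-max principle and the bound $|\int_\T v|f|^2|\lesssim\|v\|_{H^\sigma}\|f\|_{H^{1/2}}^2$, each $\lambda_k$ is continuous on $H^0_0$ for the $H^\sigma$ norm. The spectral projection and the reduced resolvent at $\lambda_k$ are
$$
-\frac1{2\pi i}\oint(L_v-\lambda)^{-1}d\lambda\qquad\mbox{and}\qquad G_k=\frac1{2\pi i}\oint(L_v-\lambda)^{-1}\frac{d\lambda}{\lambda-\lambda_k},
$$
the integrals being taken over a small circle around $\lambda_k$. By the Neumann series, $\lambda_k$ and these operators from $H^\sigma_+$ to $H^{\sigma+1}_+$ depend smoothly on $v$ for the $H^\sigma$ norm. So does $f_k\in H_+^{\sigma+1}$, because the scalar products in \eqref{norm} do not vanish. The set $\cK$ is compact in $H^\sigma$. Hence all these objects, as well as the inverses of the scalar products in \eqref{norm}, are bounded and Lipschitz on $\cK$ for the $H^\sigma$ norm.

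\subsection{The gradients}
Denote by a dot the derivative in a real direction $\phi$. Differentiating $L_vf_k=\lambda_kf_k$, we find
$$
\dot\lambda_k=-\int_\T\phi|f_k|^2,\qquad\dot f_k=G_k\Pi(\phi f_k)+i\alpha_kf_k,\qquad\alpha_k\in\R .
$$
In particular $\langle\dot f_k,h\rangle=\int_\T\phi f_k\overline{G_kh}+i\alpha_k\langle f_k,h\rangle$ for $h\in H^0_+$. The conditions \eqref{norm} determine the $\alpha_k$ through
\begin{align*}
\alpha_0\langle f_0,1\rangle&=-\im\int_\T\phi f_0\,\overline{G_01},\\
(\alpha_k-\alpha_{k-1})\langle f_k,e^{ix}f_{k-1}\rangle&=\im\int_\T\phi\Big(f_{k-1}\overline{G_{k-1}\Pi(e^{-ix}f_k)}-f_k\overline{G_k(e^{ix}f_{k-1})}\Big).
\end{align*}
It follows that $d\Phi(v)\phi=\int_\T a(v)\phi$, where $a(v)$ is a finite linear combination of products $h_1\bar h_2$. The coefficients are bounded and Lipschitz on $\cK$, and each factor is one of the functions
$$
f_k,\qquad G_k1,\qquad G_k(e^{ix}f_{k-1}),\qquad G_{k-1}\Pi(e^{-ix}f_k).
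$$

Let $h$ be one of these functions. It is bounded and Lipschitz on $\cK$ with values in $H^{\sigma+1}\subset L^\infty$, which gives the second estimate in \eqref{g1}. The identity $(L_v-\lambda_k)G_kf=f-\langle f,f_k\rangle f_k$ shows that $L_vh$ is bounded in $L^\infty$. Hence $Dh=L_vh+\Pi(vh)$ is bounded in $L^2$, which gives the first estimate in \eqref{g1}.

Finally, $\Pi(vh)=hP_+v+\Pi(hP_-v)$, and
$$
\|\Pi(hP_-v)\|_{L^\infty}\le\sum_{\xi\ge1}|\hat h(\xi)|\sum_{1\le\zeta\le\xi}|\hat v(-\zeta)|\lesssim\|v\|_{H^s}\sum_{\xi\ge1}\xi^{1/2-s}|\hat h(\xi)|\lesssim\|v\|_{H^s}\|h\|_{H^1}.
$$
Therefore $\partial_xh-i(P_+v)h$ is bounded in $L^\infty$. Since $\overline{P_+v}=P_-v$, each product $h_1\bar h_2$ satisfies \eqref{g2}, and so does $a(v)$. \fin

\end{document}
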